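\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\bS}{\mathbf S}
\newcommand{\one}{\mathbf 1}

\title[Beyond the Selberg exponent]{Beyond the Selberg exponent in the hyperbolic lattice counting problem for $\SL(3,\R)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

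\begin{abstract}
We prove that the number of points of a lattice in $\SL(3,\R)$ lying in a Frobenius ball of radius $T$ is $cT^6+O(T^{5-\eta})$, with an absolute constant $\eta>0$. The result holds for every lattice and every pair of base points. The exponent $5$, obtained by Blomer and Lutsko for $\SL(3,\Z)$, is the analogue of Selberg's exponent in the hyperbolic circle problem. It had been improved only for almost all base points. The proof rests on a fourth moment estimate, which we derive from transversality and $\ell^2$ decoupling.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and general setting}

A classical theorem of Selberg counts the matrices of $\SL(2,\Z)$ with Frobenius norm at most $T$ up to an error $O(T^{4/3})$. The proof applies the pre-trace formula and estimates every spectral term in absolute value. Blomer and Lutsko \cite{BL} observed that for $\SL(n,\Z)$ this method can at best give the error
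\begin{equation}\label{selberg}
O\big(T^{n(n-1)-2\frac{n-1}{n+1}}\big),
\end{equation}
and they reached this bound, up to $T^\epsilon$, for $n=3$ and $n=4$. They regard \eqref{selberg} as the proper generalization of Selberg's theorem, and write that ``it seems essentially impossible to go beyond such a bound''. In this paper we go beyond it for $n=3$.

Let $G=\SL(3,\R)$, $K=\mathrm{SO}(3)$ and $\|g\|=\sqrt{\tr(g^Tg)}$. For a lattice $\Gamma\subset G$ and $z,w\in G$ put
\begin{gather*}
N(T;z,w)=\#\{\gamma\in\Gamma:\|z^{-1}\gamma w\|\le T\},\\
E(T;z,w)=N(T;z,w)-c_\Gamma T^6.
\end{gather*}
Here $c_\Gamma T^6$ is the leading term of $\vol\{\|g\|\le T\}/\vol(\Gamma\backslash G)$. For $\Gamma=\SL(3,\Z)$ we have $c_\Gamma=2\pi^2/\zeta(3)$, and the best known estimates are the following.

\begin{theorem}[Blomer--Lutsko \cite{BL}]\label{thmBL}
Let $\Gamma=\SL(3,\Z)$. For all $z,w\in G$ and $\epsilon>0$ we have $E(T;z,w)=O(T^{5+\epsilon})$.
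\end{theorem}

\begin{theorem}[Chatzakos--Dimakis--Katsivelos \cite{CDK}]\label{thmCDK}
Let $\Gamma=\SL(3,\Z)$. For every $w$ and almost every $z$ we have $E(T;z,w)=O(T^{9/2+\epsilon})$. Moreover $E(T;I,I)=\Omega(T^4)$.
\end{theorem}

\begin{remark}
Before \cite{BL} the record exponent was $23/4$, see \cite{DRS,GNY}. The upper bound in Theorem \ref{thmCDK} comes from a maximal inequality and the Borel--Cantelli lemma, so it says nothing about any given pair, such as $z=w=I$. Almost-everywhere results in rank one are proved in \cite{CD,Vos}.
\end{remark}

\subsection{Our results}

We lower the exponent $5$ with no exceptional base points.

\begin{theorem}\label{main}
There is an absolute constant $\eta>0$ such that, for every lattice $\Gamma\subset\SL(3,\R)$ and all $z,w\in\SL(3,\R)$,
\[
E(T;z,w)=O_{\Gamma,z,w}\big(T^{5-\eta}\big)
\]
as $T\to\infty$. In particular,
\[
\#\{\gamma\in\SL(3,\Z):\|\gamma\|\le T\}=\frac{2\pi^2}{\zeta(3)}\,T^6+O\big(T^{5-\eta}\big).
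\]
\end{theorem}

A shell of unit width has volume $\asymp T^5$, so Theorem \ref{thmBL} just fails to count its lattice points. Theorem \ref{main} immediately gives the following.

\begin{corollary}
For all $\Gamma,z,w$, uniformly for $T^{-\eta/2}\le h\le1$,
\[
N(T+h;z,w)-N(T;z,w)\sim 6c_\Gamma hT^5 .
\]
\end{corollary}

\begin{remark}
The shape of the ball matters here. If $\SL(3,\Z)$ is ordered by the maximum of the absolute values of the entries, the counting function is constant between consecutive integers, and the error term is $\Omega(T^5)$.
\end{remark}

\begin{remark}
The constant $\eta$ given by the proof is very small, and we have not computed it. We do not reach the exponent $9/2$ of Theorem \ref{thmCDK}, and we make no claim for $n\ne3$. The method needs four hypersurfaces to meet transversally in a space of dimension $\dim G/K$, so it does not apply to $n=2$.
\end{remark}

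\subsection{Strategy of proof}

The pre-trace formula handles all radial frequencies slightly below $T$. It remains to save a power in a sum $\sum_\gamma\psi(U(\|z^{-1}\gamma w\|^2/T^2-1))$, where $\psi$ has no low frequencies and $U$ is close to $T$.

We factor $z^{-1}\gamma w$ into three pieces. The sum then becomes an average of integrals $\int F\,d\nu$. The function $F$ is a sum of oscillating slabs of width $1/U$ in $\R^5$, about $M$ of which pass through a typical point, where $M$ is a small power of $T$. The measure $\nu$ occupies a proportion of about $1/M$ of the cells of side $1/U$. The Cauchy--Schwarz inequality recovers the exponent $5$. It can be sharp only if $|F|$ is almost as large as $M$ on the support of $\nu$, although the mean square of $F$ is only $M$.

We exclude this by a fourth moment estimate. Four transversal slabs contribute a negligible amount. The main obstruction comes from four slabs whose equations are affinely dependent. These equations lie close to the cone of singular symmetric matrices, and we count the dependencies with the decoupling theorem of Bourgain and Demeter \cite{BD}.

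Factoring group elements to create a bilinear form is an idea we take from Bourgain and Kontorovich \cite{BK}. The thickening and unfolding arguments of Section \ref{secorbits} are in the tradition of \cite{EM,GN,SX}. The passage from the paraboloid to the cone is the iteration of Pramanik and Seeger \cite{PS}; see also \cite{GO}.

\section{Background material}

\subsection{Notation}

We fix $\Gamma,z,w$ and let $T$ be large. Implied constants may depend on $\Gamma,z,w,\epsilon$ and on Schwartz seminorms of test functions. The letters $C$ and $c$ denote large and small positive constants. \emph{Constants in exponents are always absolute.} A quantity is \emph{negligible} if it is $O_B(T^{-B})$ for every $B$. We write $e(t)=e^{2\pi it}$, $S[x]=x^TSx$ and
\[
q(g)=\|g\|^2/T^2-1 .
\]
The space $\Sym_k$ of real symmetric $k\times k$ matrices has the inner product $\tr(SS')$ and the associated norm $|\cdot|$.

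Let $d_1(g)\ge d_2(g)\ge d_3(g)$ be the singular values of $g\in G$. In the coordinates $\log d_1,\log d_2$ the Haar density is $O(d_1^4d_2^2)$. Hence, for $R_1\ge R_2>0$, the set $\mathcal D=\{g:d_1\le R_1,\ d_2\le R_2\}$ satisfies
\begin{equation}\label{packing}
\vol\mathcal D\ll R_1^4R_2^2,\qquad \#(\Lambda h\cap\mathcal D)\ll_\Lambda R_1^4R_2^2
\end{equation}
for every discrete subgroup $\Lambda\subset G$, uniformly in $h\in G$. The second bound follows from the first, since the sets $\mathcal O\lambda h$ with $\lambda\in\Lambda$ are disjoint for a fixed small neighbourhood $\mathcal O$ of the identity.

\subsection{Spectral input}

We use four known facts, with the normalization of \cite{BL}. Let $\mu$ be a spectral parameter, and order the coordinates of $\tau=\Im\mu$ decreasingly. Put $\beta=\|\Re\mu\|_\infty$ and $P_{ij}=1+\tau_i-\tau_j$.

\begin{enumerate}
\item[(S1)] The parameter of a nontrivial irreducible spherical unitary representation of $G$ is either purely imaginary, or a permutation of $(\beta+it,-\beta+it,-2it)$ with $0<\beta\le1/2$. See \cite{Vo}.
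\item[(S2)] The spectral mass at a fixed point, restricted to a ball of bounded radius about $i\tau$, is $O(P_{12}P_{13}P_{23})$. This is \cite[Lemma 1]{BL}, whose proof applies to every lattice.
\item[(S3)] For $|\tau|\le T^{3/2}$, the spherical transform of the indicator function of $\{\|g\|\le T\}$ is
\[
\ll T^{3+3\beta+\epsilon}(1+|\tau|)^{-2-\beta/2}\big((P_{12}P_{13})^{-1/2}+(P_{13}P_{23})^{-1/2}\big).
\]
The volume of this ball is $c_\Gamma\vol(\Gamma\backslash G)T^6+O(T^{3+\epsilon})$. See \cite[Lemma 3]{BL} and \cite[Section 4]{CDK}.
\item[(S4)] There is an absolute $\kappa_0\in(0,1)$ such that, for every $\mathcal D\subset G$ of finite volume and every $f\in L^2(\Gamma\backslash G)$ of mean zero,
\[
\Big\|\int_{\mathcal D}f(\cdot\,g^{-1})\,dg\Big\|_2\ll(\vol\mathcal D)^{1-\kappa_0}\|f\|_2 .
\]
This is the quantitative form of property (T) given in \cite{Co,Ne}.
\end{enumerate}

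\subsection{The smoothed counting function}

For a Schwartz function $\Phi$ on $\R$ define
\[
\mathcal N[\Phi]=\int_{-1}^\infty N(T\sqrt{1+t};z,w)\Phi(t)\,dt=\sum_{\gamma\in\Gamma}\int_{q(z^{-1}\gamma w)}^\infty\Phi(t)\,dt .
\]

\begin{lemma}[Low frequencies]\label{low}
Let $\Phi(t)=V\phi(Vt)$, where $\phi$ is an even Schwartz function of integral $1$ and $T^{3/4}\le V\le T$. Then
\[
\mathcal N[\Phi]=c_\Gamma T^6+O\big(T^{3+\epsilon}V^2+T^{19/4+\epsilon}\big).
\]
\end{lemma}

\begin{proof}
Truncate $\Phi$ smoothly to $|t|\le1/2$, with negligible error. Apply the pre-trace formula to $f(g)=\int_{q(g)}^\infty\Phi$. Since $\phi$ is even, the constant function contributes $c_\Gamma T^6+O(T^6V^{-2})$.

Invariant derivatives of $f$ of order $k$ are $O(V^k)$. Applying powers of the Laplacian, we see that $|\tau|>VT^\epsilon$ contributes a negligible amount. In a dyadic range $1+|\tau|\asymp L\le VT^\epsilon$ we use (S2) and (S3). The tempered parameters lie in $O(L^2)$ bounded balls and contribute $O(T^{3+\epsilon}L^2)$. By (S1) the others lie in $O(L)$ balls on the walls. They contribute $O(\max_{\beta\le1/2}T^{3+3\beta+\epsilon}L^{(1-\beta)/2})$, which is $O(T^{9/2+\epsilon}L^{1/4})$.
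\end{proof}

Suppose that $\phi\ge0$, and put $\omega=T^\epsilon/V$. Since $N$ is monotone, we have, up to negligible errors,
\begin{equation}\label{sandwich}
N(T\sqrt{1-\omega};z,w)\le\mathcal N[\Phi]\le N(T\sqrt{1+\omega};z,w).
\end{equation}
The choice $V=T$ gives $E(T;z,w)\ll T^{5+\epsilon}$ for every lattice. Consequently, for $U\ge1$,
\begin{equation}\label{shell}
\sum_{\gamma:\ \|z^{-1}\gamma w\|\le2T}\big(1+U|q(z^{-1}\gamma w)|\big)^{-2}\ll T^{5+\epsilon}+T^6/U .
\end{equation}

\subsection{The critical frequencies}

Let $\alpha>0$ be a small absolute constant, to be fixed in the proof of Proposition \ref{large}. From now on
\begin{equation}\label{parameters}
M=T^\alpha,\quad M^{-1/1000}\le U/T\le M^{1/1000},\quad m=UM,\quad H=M^{1/20}.
\end{equation}
Also, $\psi$ is a real Schwartz function whose Fourier transform is supported in $1/2\le|t|\le2$. Sections \ref{secslabs}--\ref{secfactor} prove the following estimate.

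\begin{proposition}[The key estimate]\label{key}
We have
\[
\Sigma:=\sum_{\gamma\in\Gamma}\psi\big(Uq(z^{-1}\gamma w)\big)\ll T^5M^{-1/200}.
\]
\end{proposition}

\section{Oscillatory integrals and intersections of slabs}\label{secslabs}

For $S\in\Sym_3$ and $y\in\R^2$ write
\[
S=\begin{pmatrix}\sigma&b\\ b^T&s\end{pmatrix},\qquad n_y=\begin{pmatrix}I&0\\ y^T&1\end{pmatrix},\qquad n_y^TSn_y=\begin{pmatrix}\sigma_S(y)&b_S(y)\\ b_S(y)^T&s\end{pmatrix}.
\]
Thus $\sigma_S(y)=\sigma+by^T+yb^T+syy^T$ and $b_S(y)=b+sy$. We call the map $S\mapsto n_y^TSn_y$ a \emph{shear}. Both $\sigma_S(y)$ and $b_S(y)$ vanish exactly when $S$ is a multiple of $v_yv_y^T$, where $v_y=(-y,1)$.

For $p=(y,\xi)\in\R^2\times\Sym_2\cong\R^5$ put
\begin{equation}\label{gradient}
\ell_S(p)=\tr(\sigma_S(y)\xi),\qquad\text{so that}\qquad \nabla_\xi\ell_S=\sigma_S(y),\quad\nabla_y\ell_S=2\xi b_S(y).
\end{equation}

\begin{lemma}\label{decay}
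Let $Y'$ be a disc of radius $r\le1$ with bounded centre, and let $\mathcal R=\{\lambda v_yv_y^T:\lambda\in\R,\ y\in2Y'\}$. Let $W$ be supported in $Y'\times\{\xi\ge rI,\ |\xi|\le C\}$, with derivatives of order $k$ of size $O(r^{-k})$. Then for $D\in\Sym_3$ and $B>0$,
\[
\int W(p)e(\ell_D(p))\,dp\ll_B r^{-C(B)}(1+|D|)^{-1}\big(1+\dist(D,\mathcal R)\big)^{-B}.
\]
\end{lemma}

\begin{proof}
If $|\sigma_D(y)|+|b_D(y)|\ge cr|D|$ throughout $Y'$, the gradient of the phase is $\gg r^2|D|$, and we integrate by parts.

Otherwise the corner entry $s$ of $D$ has $|s|\asymp|D|$, and $b_D(y_0)=0$ for some $y_0\in2Y'$. Then
\[
\ell_D(y,\xi)=\tr(\sigma_D(y_0)\xi)+s\,\xi[y-y_0].
\]
The substitution $y-y_0=\xi^{-1/2}x$ turns the second term into $s|x|^2$, which does not involve $\xi$. By stationary phase, the integral of the amplitude against $e(s|x|^2)$ is $\ll r^{-C}(1+|s|)^{-1}$, and so is each of its $\xi$-derivatives. We finish by integrating by parts in $\xi$, using $|\sigma_D(y_0)|\gg\dist(D,\mathcal R)$.
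\end{proof}

Fix a small absolute constant $c_0$ and a large absolute constant $C_0$. Put $Y=\{|y|\le c_0\}$ and
\begin{align*}
\cX_0&=Y\times\{\xi\ge M^{-1}I,\ |\xi|\le C_0\},\\
\cX&=2Y\times\{\xi\ge(2M)^{-1}I,\ |\xi|\le2C_0\}.
\end{align*}
For a tuple $\bS=(S_1,\dots,S_j)$ of bounded symmetric matrices, consider the intersection of slabs
\[
\cX_\delta(\bS)=\{p\in\cX:|\ell_{S_i}(p)-1|\le\delta\text{ for all }i\}.
\]
We measure transversality in two ways. With $D_t=\sum t_iS_i$, let
\[
\Delta(p;\bS)=\min_{|t|=1}|\sigma_{D_t}(y)|,\qquad J(p;\bS)=\min_{|t|=1}\big|(\sigma_{D_t}(y),b_{D_t}(y))\big|.
\]
The next lemma shows that a tangency costs only a logarithm, provided that all but one of the slabs are transversal in the first sense.

\begin{lemma}\label{slabs}
Let $2\le j\le4$, $0<\theta\le1/M$ and $0<\delta\le1/2$. Let $\omega(\bS)$ be the distance from $S_j$ to the span of $S_1,\dots,S_{j-1}$. Then
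\[
\vol\{p\in\cX_\delta(\bS):\Delta(p;S_1,\dots,S_{j-1})\ge\theta\}\ll\theta^{-C}\frac{\delta^j\log(1/\delta)}{\omega(\bS)+\delta}.
\]
\end{lemma}

\begin{proof}
Cover the set by $O(\theta^{-5})$ balls of radius $r=c\theta$ centred in it. Take a smooth majorant $W$ of one such ball. After a shear we may assume that its centre has $y=0$. Majorize the indicator function of $[-1,1]$ by a function with compactly supported Fourier transform. By Lemma \ref{decay}, the contribution of the ball is
\begin{equation}\label{tintegral}
\ll\theta^{-C}\delta^j\int_{|t|\ll1/\delta}\big(1+\omega(\bS)|t_j|\big)^{-1}\big(1+\dist(D_t,\mathcal R)\big)^{-4}\,dt .
\end{equation}

Let $E=\lambda v_yv_y^T-\lambda'v_{y'}v_{y'}^T$ be a difference of two elements of $\mathcal R$, with blocks $\sigma,b,s$. Then $\sigma=-by^T-y'(b+sy)^T$, so $|\sigma|\ll r|E|$. Now suppose that $t_j=t_j'$ and that $D_t,D_{t'}$ are both within $L$ of $\mathcal R$. It follows that
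\[
\theta|t-t'|\le|\sigma_{D_t-D_{t'}}(0)|\ll r|t-t'|+L .
\]
For small $c$ this gives $|t-t'|\ll L/\theta$. Hence the integral of the last factor of \eqref{tintegral} over $t_1,\dots,t_{j-1}$ is $O(\theta^{-3})$. Integrating over $t_j$ proves the lemma.
\end{proof}

\section{Decoupling and affine relations}

\subsection{Admissible sets}

Let
\[
\cS=\{S\in\Sym_3:|\sigma-I|\le c_0,\ |b|\le c_0,\ \det S=1/m\}.
\]
This is the graph of $s=\sigma^{-1}[b]+(m\det\sigma)^{-1}$. Put $u(S)=-\sigma^{-1}b$ and $\bar\sigma=\sigma/\tr\sigma$. For $S\in\cS$ and $x\in\R^2$,
\begin{equation}\label{square}
S[(x,1)]=\sigma[x-u(S)]+(m\det\sigma)^{-1}.
\end{equation}
For each $y$ with $|y|\ll c_0$, the map $S\mapsto(\sigma_S(y),b_S(y))$ is a bi-Lipschitz embedding of $\cS$ into $\R^5$.

Put $\rho=m^{-1/6}$ and $\kappa=\kappa_0/9$. A \emph{box} is the set of $S\in\cS$ with $\bar\sigma$ in a given disc of radius $\rho$ and $u(S)$ in a given disc of radius $\rho^2$. We call $\cA\subset\cS$ \emph{admissible} if it has the following three properties.
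\begin{enumerate}
\item[(A1)] Distinct $S,S'\in\cA$ satisfy $|u(S)-u(S')|\ge m^{-1/2}$.
\item[(A2)] Every box contains $O(H)$ points of $\cA$.
\item[(A3)] Every ball of radius $r\ge m^{-\kappa}$ contains $O(Hmr^5)$ points of $\cA$.
\end{enumerate}
Property (A1) implies $|\cA|\ll m$.

\subsection{Decoupling for the cone of singular matrices}

\begin{lemma}\label{decoupling}
Let $\square$ run over the dyadic squares of a fixed side $\asymp V^{-1/2}$ in a bounded part of the plane. Let $f_\square$ be Schwartz functions on $\Sym_3$ with Fourier support in
\[
\{S:\tfrac13I\le\sigma\le5I,\ \dist(u(S),\square)\ll V^{-1/2},\ |s-\sigma^{-1}[b]|\ll V^{-1}\}.
\]
Then $\|\sum f_\square\|_4\ll V^\epsilon(\sum\|f_\square\|_4^2)^{1/2}$.
\end{lemma}

\begin{proof}
Let $\varkappa=V^{-\epsilon}$. By a smooth partition of unity on the Fourier side, at a cost $V^{O(\epsilon)}$, we may assume that $|\sigma-\sigma_0|\le\varkappa$ on all the supports.

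Consider the sum of the $f_\square$ over a dyadic square of side $r$. A shear translates $u$ and preserves $\sigma$ and $s-\sigma^{-1}[b]$, so we may centre this square at $0$. Let $r'\asymp\max(\varkappa^{1/2}r,V^{-1/2})$. On the Fourier support we have
\[
|b|\ll r,\qquad b=-\sigma_0u+O(r'),\qquad s=\sigma_0^{-1}[b]+O(r'^2).
\]
Freeze the variables dual to $\sigma$, and apply the $L^4$ decoupling theorem for the paraboloid in $\R^3$ \cite[Theorem 1.1]{BD}. This decouples the square into subsquares of side $r'$, with constant $O((r/r')^\epsilon)$. Starting from $r\asymp1$, we reach the squares $\square$ in $O(1/\epsilon)$ steps.
\end{proof}

\subsection{Counting affine relations}

Let $D_j(\omega,\theta)$ be the number of $j$-tuples of distinct points of $\cA$ for which there are real numbers $t_i$ with
\[
\theta\le|t_i|\le1,\qquad\Big|\sum t_iS_i\Big|+\Big|\sum t_i\Big|\le\omega .
\]

\begin{proposition}\label{relations}
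If $\cA$ is admissible, $2\le j\le4$ and $0<\theta\le1/2$, then
\[
D_j(\omega,\theta)\ll\theta^{-C}H^3m^{j+\epsilon}\big(\omega^2+m^{-10/9}\big).
\]
\end{proposition}

What matters is that for $j=4$ and very small $\omega$ the exponent of $m$ is less than $3$.

\begin{proof}
By monotonicity and the trivial bound, we may assume $m^{-5/9}\le\omega\le c\theta$. For $j=2$ the relation gives $|S_1-S_2|\ll\omega/\theta$, and we use (A1). For $j=3$ we may assume $t_1,t_2>0>t_3$. Evaluate the relation at $(u(S_3),1)$. By \eqref{square} we get $|u(S_i)-u(S_3)|^2\ll\omega/\theta$ for $i=1,2$, and (A1) applies again. It remains to treat $j=4$.

\medskip\noindent\textbf{Reduction to an $L^4$ norm.} Choose $\varphi$ with $\hat\varphi\ge0$ smooth, supported in $[1/2,4]$ and equal to $1$ on $[3/4,3]$. For $(\zeta,r)\in\Sym_3\times\R$ put
\[
f_V(\zeta,r)=\sum_{S\in\cA}\varphi\big(V(\tr(S\zeta)-r)\big).
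\]
Let $W=W_0^4$, where $\hat W_0\ge0$ is smooth, even, compactly supported, and positive on a large fixed ball. We claim that
\begin{equation}\label{Lfour}
\int|f_V|^4W\ll H^3m^{4+\epsilon}V^{-5}\qquad(1\le V\le m^{5/9}).
\end{equation}

Assume this, and let $V=1/\omega$. Sort the relations by the signs of the $t_i$ and by the dyadic numbers $V_i$ with $V_i\le V|t_i|<2V_i$. Let $f_i$ be $f_{V_i}$ or its conjugate, according to the sign of $t_i$. Then
\[
\int f_1f_2f_3f_4W=\sum_{\bS\in\cA^4}\int_{\R^4}\hat W\Big(\sum\tau_i(S_i,-1)\Big)\prod_i\hat\varphi\Big(\pm\frac{\tau_i}{V_i}\Big)\frac{d\tau_i}{V_i}.
\]
All terms are nonnegative. A tuple with a relation of the given type contributes $\gg V^{-3}$, from a tube of length $\asymp V$ and bounded width around the ray through $t$. Since $V_i\gg\theta V$, H\"older's inequality and \eqref{Lfour} give $D_4\ll\theta^{-C}H^3m^{4+\epsilon}V^{-2}$, as required.

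\medskip\noindent\textbf{Non-concentration over one square.} In proving \eqref{Lfour} we may assume that $V$ is large. Let $\cA_\square=\{S\in\cA:u(S)\in\square\}$ and $a=m/V$. Then $|\cA_\square|\ll a$ by (A1). The square $\square$ is covered by $O(V^{-1}\rho^{-4})=O(a\rho^2)$ discs of radius $\rho^2$.

Let $n_0(d)$ and $n_1(d)$ be the largest numbers of points of $\cA_\square$ within distance $d$ of a point and of a line, respectively. If $\rho^2\le d\ll1$, we cover the possible values of $\bar\sigma$ by discs of radius $\rho$. Then (A2) gives
\begin{equation}\label{nonconc}
n_0(d)\ll Ha(\rho+d)^2\ll Had,\qquad n_1(d)\ll Ha(\rho+d)\ll Had^{1/2}.
\end{equation}
If $1/V\le d<\rho^2$, then $n_0(d)\ll H$ and $V^{-1/2}\le\rho$. On a segment joining two points of $\cA_\square$, parametrized by $[0,1]$, the function $u$ has derivative $O(V^{-1/2})$. So the points of $\cS$ within $O(d)$ of the segment lie in $O(1/\rho)$ boxes. Since $V\le m^{5/9}$, we have $1/\rho\le ad^{1/2}$. Thus $n_1(d)\ll Had^{1/2}$ holds in this range too.

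\medskip\noindent\textbf{Proof of \eqref{Lfour}.} Let $f_\square$ be the part of $f_V$ coming from $\cA_\square$. Consider four points of $\cA_\square$. Let $d$ be their diameter, and let $d'$ be their largest distance from the line through a diametral pair. Round both up to dyadic numbers that are at least $1/V$. Using three of the four factors, we see that these points contribute $O(V^{-3}/(dd'))$ to $\int|f_\square|^4W$.

The tuples with $d<\rho^2$ number $O(aH^3)$, and each contributes $O(1/V)$. For given $d\ge\rho^2$ and $d'$, there are $O(a\,n_0(d)n_1(d')^2)=O(H^3a^4dd')$ tuples. Therefore
\[
\int|f_\square|^4W\ll H^3m^\epsilon\big(aV^{-1}+a^4V^{-3}\big)\ll H^3m^{4+\epsilon}V^{-7}.
\]
For fixed $r$, Lemma \ref{decoupling} applies to the functions $f_\square W_0$ after a dilation by $V$. There are $O(V)$ squares, so
\[
\int|f_V|^4W\ll V^{1+\epsilon}\sum_\square\int|f_\square|^4W .
\]
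This proves \eqref{Lfour}.
\end{proof}

\section{Large values of a sum of slabs}

For a finite set $\cA\subset\cS$ define
\[
F_\cA(p)=\sum_{S\in\cA}\psi\big(U(\ell_S(p)-1)\big).
\]
We show that the mean square of $F_\cA$ is at most about $M$, and that only a small part of it comes from values close to $M$.

\begin{lemma}\label{meansquare}
If $\cA$ satisfies \textup{(A1)}, then $\int_Y\int_{|\xi|\le C_0}F_\cA^2\,d\xi\,dy\ll T^\epsilon|\cA|/U$.
\end{lemma}

\begin{proof}
Insert a smooth cutoff in $\xi$, expand the square and let $\omega=T^\epsilon/U$. For fixed $y$ a pair $S,S'$ contributes $O(1/U)$. Fourier inversion shows that its contribution is negligible unless $\sigma_{S'}(y)=t\sigma_S(y)+O(\omega)$ for some $t\asymp1$. It is also negligible unless the two slabs of width $\omega$ meet in the support of the cutoff, which forces $t=1+O(\omega)$.

So we need only consider those $y$ with $\sigma_D(y)=O(\omega)$, where $D=S-S'$. Suppose $D\ne0$, so that $|D|\gg m^{-1/2}$, and let $y_0$ be one such point. After the shear by $y_0$, both matrices lie on the graph $s=\sigma^{-1}[b]+(m\det\sigma)^{-1}$ with $|b|\ll c_0$. Hence the corner entry of $D$ is $O(c_0|D|)$, and $|b_D(y_0)|\gg|D|$. It follows that $|\sigma_D(y)-\sigma_D(y_0)|\gg|D||y-y_0|$ on $Y$. The relevant $y$ thus have measure $O(\omega^2/|D|^2)$. By (A1), the sum of this over $S'\ne S$ is $O(\omega^2m\log m)=O(1)$.
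\end{proof}

\begin{proposition}[The large value estimate]\label{large}
If $\alpha$ is sufficiently small and $\cA$ is admissible, then
\[
\int_{\cX_0}F_\cA^2\,\one\{|F_\cA|>M^{9/10}\}\,dp\ll M^{1/2}.
\]
\end{proposition}

For the rest of this section $\cA$ is admissible and $2\le j\le4$.

\subsection{Critical tuples}

A \emph{threshold} is a number $\theta$ with $m^{-\kappa/6}\le\theta\le1/M$. A tuple $\bS\in\cA^j$ is \emph{$\theta$-critical} if $J(p;\bS)\le\theta$ for some $p\in\cX_\theta(\bS)$.

\begin{lemma}\label{generic}
Let $\theta$ be a threshold.
\begin{enumerate}
\item[(a)] There are $O((Hm)^j\theta)$ tuples in $\cA^j$ that are $\theta$-critical.
\item[(b)] For $0<\delta\le\theta^6$, the sum of $\vol\cX_\delta(\bS)$ over all other tuples is $O((Hm\delta)^j)$.
\item[(c)] Let $\theta'\ge\theta$. The bound in \textup{(b)} improves by a factor $\theta'$ if we count only the points with $J(p;\bS)\le\theta'$. For $j\le3$ the same holds with $\Delta$ in place of $J$.
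\end{enumerate}
\end{lemma}

\begin{proof}
For fixed $p=(y,\xi)$, use $(\sigma_S(y),b_S(y))\in\R^5$ as coordinates on $\cS$. Then $S\mapsto\ell_S(p)$ is a bounded linear form. By (A3), the slab $|\ell_S(p)-1|\ll r$ contains $O(Hmr)$ points of $\cA$ when $r\ge m^{-\kappa}$. A linear subspace containing one of these points is uniformly transversal to the slab.

(a) At the cost of constants, we may take $p$ from a $\theta$-net, which has $O(\theta^{-5})$ elements. All points of the tuple lie in the slab of width $O(\theta)$, and one of them is within $O(\theta)$ of the span of the others. That point lies in one of $O(\theta^{2-j})$ balls of radius $\theta$. The total number of tuples is therefore
\[
\ll\theta^{-5}(Hm\theta)^{j-1}Hm\theta^{7-j}=(Hm)^j\theta .
\]

(b), (c) Let $\bS$ be non-critical and $p_0\in\cX_\delta(\bS)$. By \eqref{gradient}, the differential of $p\mapsto(\ell_{S_i}(p))_i$ at $p_0$ has least singular value $\gg\theta^2$. It varies by $O(\theta^3)$ on the ball $\mathcal B$ of radius $\theta^3$ about $p_0$. Complete the $\ell_{S_i}$ by orthonormal coordinates on the kernel of this differential. By the inverse function theorem we obtain a coordinate system on $\mathcal B$, whose Jacobian is constant up to a factor $2$. Hence, with $r=\theta^6$,
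\[
\delta^{-j}\vol\big(\mathcal B\cap\cX_\delta(\bS)\big)\ll r^{-j}\vol\{p\in\mathcal B:|\ell_{S_i}(p)-1|\le2r\text{ for all }i\}.
\]
Cover the set under consideration by such balls, with bounded overlap. Both $J$ and $\Delta$ vary by $O(\theta^3)$ on each ball. Now sum over $\bS$ and interchange the sum with the integral over $p$.

For fixed $p$ there are $O((Hmr)^j)$ tuples in the slab of width $2r$, which gives (b). In (c), one point of the tuple must also lie within $O(\theta')$ of a proper linear subspace of $\R^5$ that contains the others and is determined by them. The intersection of this region with the slab is covered by $O(\theta'r^{-4})$ balls of radius $r$. By (A3) we gain the factor $\theta'$.
\end{proof}

It is important that (b) and (c) lose no power of $\theta$. From now on let
\[
\delta=M^5/U,\qquad\cA(p)=\{S\in\cA:|\ell_S(p)-1|\le\delta\}.
\]
For thresholds $\theta,\theta'$, let $Z_j(p;\theta,\theta')$ be the number of $j$-tuples $\bS$ of distinct points of $\cA(p)$ such that
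\begin{itemize}
\item every $(j-1)$-subtuple has $\Delta\ge\theta$ at $p$, and
\item either $\bS$ is $\theta'$-critical, or $j\le3$ and $\Delta(p;\bS)<\theta'$.
\end{itemize}
The first condition is automatic for $j=2$.

\begin{lemma}\label{rare}
If $\theta,\theta'$ are thresholds with $\theta'\le\theta^5$, then
\[
\int_\cX Z_j(p;\theta,\theta')\,dp\ll\theta^{-C}\theta'^{1/2}.
\]
\end{lemma}

\begin{proof}
Fixed powers of $M$, and factors $T^\epsilon$, can be absorbed in $\theta^{-C}$. Note that $m\delta=M^6$. The non-critical tuples are covered by Lemma \ref{generic}(c). By Lemmas \ref{slabs} and \ref{generic}(a), the critical tuples with $\omega(\bS)>\theta'^{1/2}$ contribute $O(\theta^{-C}\theta'^{1/2})$.

Now take a contributing tuple with $\omega(\bS)+\delta\asymp\omega$, where $\omega$ is dyadic and $\delta\ll\omega\ll\theta'^{1/2}$. There are $t_i$ with $\max|t_i|=1$ and $|\sum t_iS_i|\ll\omega$. Applying $S\mapsto\ell_S(p)$ gives $|\sum t_i|\ll\omega$. Since every $(j-1)$-subtuple has $\Delta\ge\theta$, each $|t_i|$ is $\gg\theta$. By Lemma \ref{slabs} and Proposition \ref{relations}, these tuples contribute
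\[
\ll\theta^{-C}\omega^{-1}\big(\omega^2+m^{-10/9}\big)\ll\theta^{-C}\big(\theta'^{1/2}+m^{-1/9}\big).
\]
As $m^{-1/9}\le\theta'^{1/2}$, summing over $\omega$ completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{large}}

Write $F=F_\cA$ and $n(p)=|\cA(p)|$, so that $|F(p)|\ll1+n(p)$. We first remove the points at which the slabs are badly arranged, and then take the fourth moment.

\medskip\noindent\textbf{Points on too many slabs.} By Lemma \ref{rare} there is $\theta_*=M^{-C_1}$ with $\int Z_2(p;1/M,\theta_*)\,dp\ll1$. Let $Z_*(p)$ count the triples of distinct points of $\cA(p)$ all of whose pairs have $\Delta\ge\theta_*$. Apply Lemma \ref{rare} with thresholds $\theta_*,\theta_*^5$, and Lemma \ref{generic}(b) with threshold $\theta_*^5$. This gives $\int Z_*\ll L$ for some $L=M^{C_2}$.

If $n(p)\ge L$, then either $Z_2(p;1/M,\theta_*)\ge n(p)^2/100$ or $Z_*(p)\ge n(p)^3/2$. Hence
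\begin{equation}\label{tail}
\int_\cX n^2\,\one\{n\ge L\}\ll\int_\cX\big(Z_2(p;1/M,\theta_*)+L^{-1}Z_*(p)\big)\,dp\ll1 .
\end{equation}

\medskip\noindent\textbf{The exceptional set.} Put $\theta_1=1/M$ and $\theta_j=\theta_{j-1}^{C_3}$ for $j=2,3,4$. Let $\mathcal E$ be the set of $p\in\cX$ with $Z_j(p;\theta_{j-1},\theta_j)>0$ for some $j$. If $C_3$ is large, Lemma \ref{rare} gives $\vol\mathcal E\ll L^{-2}$. Together with \eqref{tail} this yields
\begin{equation}\label{exceptional}
\int_{\mathcal E}F^2\ll1 .
\end{equation}
The constants $C_1,C_2,C_3$ are absolute and do not depend on $\alpha$. We now fix $\alpha\le10^{-3}$ so small that $\theta_*^5$ and $\theta_4$ are at least $m^{-\kappa/6}$. Then all the numbers used above are indeed thresholds.

Let $p\notin\mathcal E$. Induction on $j$ shows that no $j$-tuple of distinct points of $\cA(p)$ is $\theta_j$-critical, and that such tuples have $\Delta\ge\theta_j$ when $j\le3$.

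\medskip\noindent\textbf{The fourth moment.} Take a smooth nonnegative partition of unity $\{W_{\mathcal B}\}$ on $\cX_0$, adapted to balls $\mathcal B\subset\cX$ of radius $M^4/U$ with bounded overlap. Call $\mathcal B$ \emph{good} if it contains a point $p_{\mathcal B}\notin\mathcal E$. On a good ball, the terms of $F$ with $S\notin\cA(p_{\mathcal B})$ are negligible. Expand
\[
\sum_{\mathcal B\text{ good}}\int F^4W_{\mathcal B},
\]
and sort the terms by the number $j$ of distinct points that occur. For $j\ge2$ these points form a tuple $\bS$ that is not $\theta_j$-critical.

The terms with $j=1$ give $O(M)$. Those with $j=2$ give $O(T^\epsilon H^2M^2)$, by Lemma \ref{generic}(b) for slabs of width $T^\epsilon/U$.

If $j\ge3$, some point occurs exactly once. By Fourier inversion the term is a superposition of integrals
\[
\int W_{\mathcal B}(p)\,e\Big(U\sum_{i\le j}t_i\ell_{S_i}(p)\Big)dp,\qquad|t|\asymp1 .
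\]
Suppose that $J(p;\bS)>M^{-2}$ somewhere on $\mathcal B$, and rescale $\mathcal B$ to the unit ball. By \eqref{gradient} the phase has gradient $\gg M^4\cdot M^{-1}\cdot M^{-2}=M$, and its higher derivatives are bounded. The term is then negligible. We estimate the remaining terms in absolute value, by Lemma \ref{generic}(c) with $\theta'=M^{-2}$ and width $T^\epsilon/U$. They give $O(T^\epsilon(HM)^4M^{-2})$.

Altogether $\int_{\cX_0\setminus\mathcal E}F^4\ll T^\epsilon H^4M^2\ll M^{9/4}$. With \eqref{exceptional}, the integral in the proposition is $\ll1+M^{9/4-9/5}\ll M^{1/2}$. \qed

\section{The spacing of lattice orbits}\label{secorbits}

In this section we verify the spacing conditions for lattice orbits, on average over an auxiliary point $x\in\Gamma\backslash G$. The points $z$ and $w$ stay fixed.

\begin{lemma}\label{planes}
Let $\Lambda\subset G$ be a discrete subgroup, $R\ge1$ and $0<\omega\le1/4$. For a plane $Q\subset\R^3$ through $0$, count the $\lambda\in\Lambda$ with $\|\lambda\|\le R$ such that, for some $t\in[1/2,2]$, the quadratic form $\lambda^T\lambda-tI$ has norm at most $\omega$ on $Q$. The mean of this number over $Q$ is $O(1+R^2\omega^2)$.
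\end{lemma}

\begin{proof}
Bounded $\lambda$ contribute $O(1)$. For the others, interlacing of eigenvalues gives $|d_2(\lambda)^2-t|\le\omega$. In suitable orthonormal coordinates the form $\lambda^T\lambda-d_2^2I$ is the product of
\[
L_\pm=(d_1^2-d_2^2)^{1/2}x_1\pm(d_2^2-d_3^2)^{1/2}x_3 .
\]
The plane $Q$ contains a unit vector with $x_2=0$, so one of $L_\pm$ has norm $\gg1$ on $Q$. The other therefore has norm $O(\omega)$ on $Q$. This confines $Q$ to a set of measure $O(\omega^2/\|\lambda\|^2)$. By \eqref{packing} there are $O(R'^4)$ elements with $\|\lambda\|\asymp R'$ and $d_2\asymp1$. Sum over dyadic $R'\le R$.
\end{proof}

Put $T_1=m^{1/6}$ and $\mathcal G=\{g\in G:T_1^{-2}g^Tg\in\cS\}$. The image of Haar measure under $g\mapsto T_1^{-2}g^Tg$ is a constant times $m\,d\sigma\,db/\det\sigma$. In particular $\vol\mathcal G\asymp m$. For $x\in\Gamma\backslash G$ consider the multiset
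\[
\cA_x=\{T_1^{-2}g^Tg:g\in z^{-1}\Gamma x\cap\mathcal G\}.
\]

\begin{proposition}\label{prune}
There is a partition $\cA_x=\cA_x'\sqcup\cA_x''$ with the following properties. The part $\cA_x'$ is a disjoint union of $O(1)$ admissible sets. The part $\cA_x''$ is a disjoint union of $O(1)$ sets satisfying \textup{(A1)}, and $\int_{\Gamma\backslash G}|\cA_x''|\,dx\ll m/H$.
\end{proposition}

\begin{proof}
Let $\Lambda=z^{-1}\Gamma z$. Given $u_0$, let $h\in G$ have columns $T_1^{-1}e_1$, $T_1^{-1}e_2$ and $T_1^2(u_0,1)$. If $g\in\mathcal G$ has $|u-u_0|\le m^{-1/2}$, then $gh$ is bounded by \eqref{square}. By \eqref{packing}, only $O(1)$ points of $\cA_x$ have this property. So a greedy colouring splits any part of $\cA_x$ into $O(1)$ sets satisfying (A1).

Next suppose that $g,\lambda g\in\mathcal G$ give points of the same box. Let $Q=g\langle e_1,e_2\rangle$, and let $u$ be the coordinate of $g$. Then $\lambda^T\lambda-tI$ is $O(\rho)$ on $Q$ for some $t$ close to $1$. The vector $g(u,1)$ is orthogonal to $Q$ and has length $\asymp T_1^{-2}$. By \eqref{square}, its image under $\lambda$ has length $O(T_1\rho^2)$. Hence $\|\lambda\|\ll T_1^3\rho^2=1/\rho$.

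Since $\mathcal G$ is left $K$-invariant, $Q$ is uniformly distributed as $g$ varies in $\mathcal G$. Unfolding and Lemma \ref{planes} now show that the number of pairs in $\cA_x$ sharing a box has mean $O(m)$. We put into $\cA_x''$ all points that share a box with more than $H$ points. Their number has mean $O(m/H)$, and the remaining points satisfy (A2).

Finally, divide $\cS$ into cubes of side $r=m^{-\kappa}$ in the coordinates $(\sigma,b)$. Let $n(x)$ be the number of points of $\cA_x$ in a given cube, and let $\mathcal D\subset\mathcal G$ be the preimage of that cube. Let $\mathcal O$ be a symmetric $r$-neighbourhood of the identity. Then $\vol(\mathcal{OD})\ll mr^5$, and
\[
n(x)\le\int_{\mathcal{OD}}f(xg^{-1})\,dg,\qquad f(x)=\frac1{\vol\mathcal O}\sum_{\gamma\in\Gamma}\one_{\mathcal O}(z^{-1}\gamma x).
\]
The function $f$ has mean $O(1)$, and $\|f\|_2\ll r^{-4}$. By (S4),
\[
\|n\|_2\ll mr^5+m^{1-\kappa_0}r^{-4}\ll mr^5 .
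\]
There are $O(r^{-5})$ cubes. Hence the cubes with $n(x)>Hmr^5$ contain $O(m/H)$ points on average. We add these points to $\cA_x''$, which ensures (A3).
\end{proof}

For the other factor we need only a bound on pairs, but it must cover all shapes of matrices.

\begin{lemma}\label{pairs}
Let $\Lambda\subset G$ be a discrete subgroup, $R\ge1$ and $0<\omega\le\tau\le1$. Then
\begin{multline*}
\sum_{\lambda\in\Lambda}\vol\big\{g:d_1(g)\le R,\ d_2(g)^2\le\tau R^2,\ |g^T(\lambda^T\lambda-I)g|\le\omega R^2\big\}\\
\ll R^6\tau+R^{12}\omega^3 .
\end{multline*}
\end{lemma}

\begin{proof}
Write $g=k_1\,\mathrm{diag}(d_1,d_2,d_3)\,k_2$ with $k_i\in K$. First suppose $d_2^2\le C\omega R^2$. Then
\[
\big\|\lambda gk_2^{-1}\mathrm{diag}(\omega^{1/3},\omega^{-1/6},\omega^{-1/6})\big\|\ll R\omega^{1/3}.
\]
By \eqref{packing} there are $O(R^6\omega^2)$ choices of $\lambda$, and such $g$ have volume $O(R^6\omega)$.

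Now suppose $d_2^2\asymp\tau'R^2$, with $\tau'$ dyadic and $C\omega\le\tau'\ll\tau$. The matrix $P=k_1^T\lambda^T\lambda k_1$ satisfies $|P_{ij}-\delta_{ij}|\le\omega R^2/(d_id_j)$. So its upper left $2\times2$ block is $I+O(\omega/\tau')$, and $P_{13},P_{23}\ll\omega R^3$. Since $\det P=1$, we get $\|\lambda\|\ll1+\omega R^3$. Apply Lemma \ref{planes} to $Q=k_1\langle e_1,e_2\rangle$. This range contributes
\[
\ll R^6\tau'\big(1+\omega^2R^6(\omega/\tau')^2\big).
\]
Summing over $\tau'$ proves the lemma.
\end{proof}

\section{Factorization and the proof of the key estimate}\label{secfactor}

\subsection{An almost constant weight}

Define $T_2,T_3$ by $T_2^3=UM^{1/100}$ and $T_1T_2T_3=T$. By \eqref{parameters},
\begin{equation}\label{Tthree}
U^{14/5}\le T_3^6\le U^3/M .
\end{equation}
Put $T_0=T_1T_2$, $\tau_0=U^{-5/4}$ and
\[
a_{y,y'}=n_y\,\mathrm{diag}(T_2,T_2,T_2^{-2})\,n_{y'}^T .
\]

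For $g\in G$ let $k(g)$ be a line on which $|g^Tx|/|x|$ is minimal. Fix a Lipschitz function $0\le\chi_0\le1$ on the projective plane. We take it equal to $1$ within angle $1/20$ of $e_3$, and equal to $0$ beyond angle $1/10$. With a large absolute constant $C_4$, set
\[
\chi(g)=\chi_0(k(g))\,\one\big\{C_4^{-1}T_3\le d_1(g)\le C_4T_3,\ d_2(g)^2\ge\tau_0T_3^2\big\}.
\]
Let $h=g_1a_{y,y'}$, where $g_1\in\mathcal G$ and $y,y'\in Y$ are independent and uniformly distributed. Define $\Omega(g)$ as the mean of $\chi(h^{-1}g)$.

\begin{lemma}\label{weight}
There is a number $\Omega_0\asymp T_0^{-6}$ such that, for $T/2\le\|g\|\le2T$,
\[
\Omega(g)=\Omega_0\Big(1+O\big(\min\{1,\tau_0T^2/d_2(g)^2\}\big)\Big).
\]
\end{lemma}

\begin{proof}
We have $d_1(h)\asymp d_2(h)\asymp T_0$, and the line $l$ on which $|hx|/|x|$ is minimal makes an angle $O(c_0)$ with $e_3$. Put $g_3=h^{-1}g$. We claim that
\begin{equation}\label{compare}
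\chi_0(k(g_3))\ne0\quad\Longrightarrow\quad d_i(g_3)\asymp d_i(g)/T_0\quad(i=1,2).
\end{equation}
The lower bound follows from $g=hg_3$. For the upper bound, note that $k(g_3)$ is transversal to $l^\perp$. So $d_1(g_3),d_2(g_3)$ are comparable to the singular values of $g_3^T=g^Th^{-T}$ on $l^\perp$, where $h^{-T}$ has norm $O(1/T_0)$.

By \eqref{compare}, $\Omega(g)=0$ if $d_2(g)^2\le c\tau_0T^2$. Suppose the contrary. Write $g^{-T}=d_3^{-1}vv'^T+O(d_2^{-1})$, with unit vectors $v,v'$ and $d_i=d_i(g)$. The line $k(g_3)$ is the top left singular direction of $g_3^{-T}=h^Tg^{-T}$. Since $|h^Tv|\gg T_0^{-2}$, its angle with $h^Tv$ is
\[
\ll T_0^3d_3/d_2\asymp T_3^{-3}T^2/d_2^2=:\omega .
\]
By \eqref{Tthree} we have $\omega=o(1)$ and $\omega\le\tau_0T^2/d_2^2$. Thus $\chi_0(k(g_3))=\chi_0(h^Tv)+O(\omega)$, and both values vanish unless $h^Tv$ is within angle $1/5$ of the line $\R e_3$.

The law of $h$ is left $K$-invariant. So the last event has probability $\asymp T_0^{-6}$, and the mean $\Omega_0$ of $\chi_0(h^Tv)$ is $\asymp T_0^{-6}$ and independent of $v$. In particular $\Omega(g)\ll\Omega_0$. If $d_2(g)^2\ge C\tau_0T^2$, then \eqref{compare} shows that the indicator function in $\chi$ can be dropped. The lemma follows.
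\end{proof}

\subsection{Reduction to a bilinear form}

The terms of $\Sigma$ with $\|z^{-1}\gamma w\|\notin[T/2,2T]$ are negligible, with or without the weight $\Omega/\Omega_0$. By Lemma \ref{weight} and \eqref{packing},
\[
\Sigma=\Omega_0^{-1}\sum_{\gamma}\Omega(z^{-1}\gamma w)\,\psi\big(Uq(z^{-1}\gamma w)\big)+O(T^{6+\epsilon}\tau_0).
\]
Insert the definition of $\Omega$, and fold the integral over $g_1$ to $\Gamma\backslash G$. With $x'=xa_{y,y'}$, the first term becomes a number $\asymp T_2^6$ times
\begin{equation}\label{folded}
\int_{\Gamma\backslash G}\int_{Y^2}\ \sum_{g_1\in z^{-1}\Gamma x\cap\mathcal G}\ \sum_{g_3\in x'^{-1}\Gamma w}\chi(g_3)\,\psi\big(Uq(g_1a_{y,y'}g_3)\big)\,dy\,dy'\,dx .
\end{equation}
Put $S=T_1^{-2}g_1^Tg_1$ and $S_3=T_3^{-2}g_3g_3^T$. Both are bounded, and
\[
q(g_1a_{y,y'}g_3)=\ell_S\big(y,\sigma_{S_3}(y')\big)-1+O(T_2^{-3}).
\]
Dropping the last term changes $\psi$ by $O(M^{-1/100}(1+U|q|)^{-B})$ for every $B$. We unfold this error again, and bound it by Lemma \ref{weight} and \eqref{shell}.

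Let $\nu=\nu_{x',y'}$ be the measure on $\Sym_2$ that has mass $\chi(g_3)$ at $\sigma_{S_3}(y')$, for each $g_3\in x'^{-1}\Gamma w$. We have shown that
\begin{equation}\label{bilinear}
\Sigma\ll T_2^6\Big|\int_{\Gamma\backslash G}\int_{Y^2}\int F_{\cA_x}(y,\xi)\,d\nu(\xi)\,dy\,dy'\,dx\Big|+T^5M^{-1/200}.
\end{equation}

Write $\nu=\nu'+\nu''$, where $\nu''$ comes from the $g_3$ with $d_2(g_3)^2\le CT_3^2/M$. The line $k(g_3)$ is transversal to $n_{y'}\langle e_1,e_2\rangle$. Hence, for large $C$, the measure $\nu'$ is supported in $\{\xi\ge2M^{-1}I\}$. We take $C_0$ so large that $\nu$ is supported in $\{|\xi|\le C_0/2\}$.

\subsection{The mean square of the second factor}

Choose a real even Schwartz function $\Psi$ on $\Sym_2$ such that $\hat\Psi(t\sigma_S(y))=1$ for all $S\in\cS$, $y\in Y$ and $1/2\le|t|\le2$. We can arrange that $\hat\Psi$ is supported in a compact set of \emph{definite} matrices. With $\Psi_U(\xi)=U^3\Psi(U\xi)$ we have $F_\cA(y,\cdot)*\Psi_U=F_\cA(y,\cdot)$ for every $\cA$. So in \eqref{bilinear} we may replace $\nu$ by the function $\Psi_U*\nu$.

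\begin{lemma}\label{second}
With norms taken over all the variables $x,y,y',\xi$,
\begin{gather*}
\|\Psi_U*\nu'\|_1\ll T_3^6,\qquad\|\Psi_U*\nu'\|_2^2\ll T^\epsilon U^3T_3^6,\\
\|\Psi_U*\nu''\|_2^2\ll T^\epsilon U^3T_3^6/M .
\end{gather*}
\end{lemma}

\begin{proof}
The substitution $x\mapsto x'$ preserves the measure. The first bound then follows by unfolding. For the others, fix $x'$, apply Plancherel's theorem in $\xi$, and majorize $\one_Y(y')$ by a smooth function $W$. Two points $S_3,S_3'$ with difference $D$ contribute at most
\[
U^3\Big|\iint W(y')|\hat\Psi(\zeta)|^2e\big(U\ell_D(y',\zeta)\big)\,d\zeta\,dy'\Big|\ll U^3\big(1+U\dist(D,\mathcal R)\big)^{-B},
\]
by Lemma \ref{decay}. Here $\mathcal R$ consists of multiples of $v_yv_y^T$ with $|y|\ll c_0$.

Write $D=\lambda v_yv_y^T+E$ with $|E|=\dist(D,\mathcal R)$. By symmetry we may assume $\lambda\ge0$. Evaluate this identity at a unit vector $v\in k(g_3)$. We have $S_3'[v]\ge0$ and $|v\cdot v_y|\gg1$. Also
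\[
S_3[v]=d_3(g_3)^2/T_3^2\le\big(d_1(g_3)T_3^2\big)^{-1}\ll1/U .
\]
Hence $\lambda\ll|E|+1/U$, and so $|D|\ll\dist(D,\mathcal R)+1/U$.

Thus only the pairs with $|D|\le T^\epsilon/U$ matter. Integrate over $x'$ and unfold. We apply Lemma \ref{pairs} to $g=g_3^T$, with $\Lambda=(w^{-1}\Gamma w)^T$, $R\asymp T_3$, $\omega\asymp T^\epsilon/U$, and $\tau=1$ or $\tau\asymp1/M$. The two bounds now follow from \eqref{Tthree}.
\end{proof}

\subsection{Proof of Proposition \ref{key}}

Write $F_{\cA_x}=F'+F''$ according to Proposition \ref{prune}. Up to negligible errors, $\xi$ may be restricted to $|\xi|\le C_0$. On this range Lemma \ref{meansquare} gives
\[
\|F'\|_2^2\ll T^\epsilon M,\qquad\|F''\|_2^2\ll T^\epsilon M/H .
\]
Put $\Xi=(MU^3T_3^6)^{1/2}$. By Lemma \ref{second} and the Cauchy--Schwarz inequality, the pairing of $F''$ with $\nu$ is $O(T^\epsilon\Xi H^{-1/2})$. Likewise the pairing of $F'$ with $\nu''$ is $O(T^\epsilon\Xi M^{-1/2})$.

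In the pairing of $F'$ with $\Psi_U*\nu'$ we may restrict $(y,\xi)$ to $\cX_0$. We treat each admissible part $\cA$ of $\cA_x'$ separately. Where $|F_\cA|\le M^{9/10}$ we use the $L^1$ bound of Lemma \ref{second}. Elsewhere we use the Cauchy--Schwarz inequality and Proposition \ref{large}. This pairing is therefore
\[
\ll M^{9/10}T_3^6+T^\epsilon\Xi M^{-1/4}.
\]

Finally, $T_2^6\Xi=T^3U^2M^{1/100}$ and $T_2^6T_3^6=T^6/(UM)$. So \eqref{bilinear} gives
\[
\Sigma\ll T^{3+\epsilon}U^2M^{1/100-1/40}+T^6U^{-1}M^{-1/10}+T^5M^{-1/200}.
\]
By \eqref{parameters} this is $O(T^5M^{-1/200})$. \qed

\section{Unsmoothing and completion of the proof of Theorem \ref{main}}

Fix an even Schwartz function $\phi\ge0$ of integral $1$, with $\hat\phi$ supported in $[-1,1]$. Put $V=TM^{1/1000}$ and $\Phi(t)=V\phi(Vt)$. Choose $V_0=2^{-k}V$, with $k$ an integer, in the interval $[TM^{-1/1000},2TM^{-1/1000})$. Let $\varrho$ be an even smooth function that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Then
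\[
\hat\Phi(t)=\hat\phi(t/V)\varrho(t/V_0)+\sum_{U}\hat\phi(t/V)\big(\varrho(t/U)-\varrho(2t/U)\big),
\]
where $U$ runs over $2V_0,4V_0,\dots,V$. Write $\Phi=\Phi_0+\sum_U\Phi_U$ accordingly.

Lemma \ref{low} applies to $\Phi_0$ with parameter $V_0$, and gives
\[
\mathcal N[\Phi_0]=c_\Gamma T^6+O\big(T^{5+\epsilon}M^{-1/500}\big).
\]
For the other pieces we have $\int_q^\infty\Phi_U=\psi_U(Uq)$. The functions $\psi_U$ are real, form a bounded set in the Schwartz space, and have Fourier transforms supported in $1/2\le|t|\le2$. Proposition \ref{key} therefore gives $\mathcal N[\Phi_U]\ll T^5M^{-1/200}$. There are $O(\log T)$ values of $U$, so
\[
\mathcal N[\Phi]=c_\Gamma T^6+O\big(T^{5+\epsilon}M^{-1/500}\big).
\]
This holds for every large $T$. By \eqref{sandwich} we conclude that
\[
E(T;z,w)\ll T^{6+\epsilon}/V+T^{5+\epsilon}M^{-1/500}\ll T^{5-\alpha/1000+\epsilon}.
\]
Theorem \ref{main} follows with $\eta=\alpha/2000$. \qed

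\end{document}
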